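# Infinitely many singularity models for the Bernoulli problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Firester, Tsiamis and Zhao proved that a foliation of the sphere by isoparametric hypersurfaces carries exactly three homogeneous solutions of the one-phase Bernoulli problem. We prove that every closed singular Riemannian foliation of the sphere of codimension at least two carries infinitely many. For every large $N$ there is a solution whose zero set on the sphere consists of exactly $N$ tubes around leaves. In particular, in every dimension $n\ge3$ there are infinitely many topological types of one-phase cones with an isolated singularity. The construction needs no symmetry. It also gives extremal domains with any prescribed first eigenvalue in every closed Riemannian manifold of dimension at least two.

## 1. Introduction

A smooth connected domain $\Omega$ in a closed Riemannian manifold $M$ is *extremal with eigenvalue* $\lambda>0$ if there is a function $u$ with
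$$
\Delta u+\lambda u=0,\quad u>0\quad\text{in }\Omega,\qquad u=0,\quad|\nabla u|=1\quad\text{on }\partial\Omega. \tag{1.1}
$$
Take $M=\mathbb S^{n-1}$ and $\lambda=n-1$, and extend $u$ by zero. Then $U(x)=|x|\,u(x/|x|)$ is a homogeneous solution of the one-phase Bernoulli problem whose free boundary is smooth away from the origin. We call $U$ a *regular cone*. Its *link* is $\partial\Omega$, and its *density* is $\Theta(U)=|\Omega|/|\mathbb S^{n-1}|$.

### Previous results

* Firester, Tsiamis and Zhao [FTZ, Theorems 1.1 and 1.2] proved that, for every foliation of $\mathbb S^{n-1}$ by isoparametric hypersurfaces and every $\lambda>0$, exactly three solutions of (1.1) are constant on the leaves. These include the earlier cones of [AC, DJ, Ho, FTW]. Their links have one or two components.
* Hines, Kolesar and McGrath [HKM] constructed regular cones in $\mathbb R^3$ whose links have any large number of components. They also constructed regular cones in $\mathbb R^4$ whose links consist of $m^2$ spheres, for $m$ large. They use explicit configurations with large finite symmetry groups. They remark that their ideas can be applied in other dimensions, but they carry out the construction only for $n=3,4$.
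* Sicbaldi [Si] constructed extremal domains that are complements of one small perturbed ball. On a closed manifold his result assumes dimension at least four and a nondegenerate critical point of the scalar curvature, and $\lambda$ is small.

See [FR] for a recent survey. To our knowledge, for each $n\ge5$ only finitely many regular cones were known up to rotation, and none had a link with more than two components.

### New results

Throughout, $(M,\mathcal F)$ is of one of two kinds.

**(I)** $M$ is a closed connected Riemannian manifold, and the leaves of $\mathcal F$ are the orbits of a compact group of isometries. The group may be finite or trivial.

**(II)** $M$ is a round sphere, and $\mathcal F$ is a singular Riemannian foliation with closed leaves. This includes the isoparametric foliations of every codimension.

Let $P$ be a principal leaf and let $k$ be its codimension. The setting of [FTZ] is (II) with $k=1$.

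**Theorem A.** *Let $M=\mathbb S^{n-1}$ and $k\ge2$. For every sufficiently large integer $N$ there is a regular cone $U_N$ in $\mathbb R^n$, constant on the leaves of $\mathcal F$, whose zero set on the sphere is a disjoint union of $N$ closed tubes around principal leaves. Each tube is diffeomorphic to $P\times\overline{B^k}$, so the link consists of $N$ copies of $P\times\mathbb S^{k-1}$. Moreover,*
$$
1-\Theta(U_N)\asymp N^{-2/(k-2)}\quad(k\ge3),\qquad -\log\bigl(1-\Theta(U_N)\bigr)\asymp N\quad(k=2).
$$

**Corollary B.** *Let $n\ge3$.*

1. *For every large $N$, some regular cone in $\mathbb R^n$ has a link consisting of exactly $N$ spheres $\mathbb S^{n-2}$. So regular cones in $\mathbb R^n$ have infinitely many topological types, and their densities accumulate at $1$.*
2. *Let $\Sigma\subset\mathbb S^{n_0-1}$ be any closed connected isoparametric hypersurface, with $3\le n_0<n$. For every large $N$, some regular cone in $\mathbb R^n$ has a link consisting of $N$ copies of $\Sigma\times\mathbb S^{n-n_0}$.*
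3. *For every torus knot and every large $N$, some regular cone in $\mathbb R^4$ has as its zero set on $\mathbb S^3$ a union of $N$ solid tori of that knot type.*
4. *A closed subgroup of $O(n)$ leaves infinitely many regular cones invariant if and only if its cohomogeneity on $\mathbb S^{n-1}$ is at least two.*

*Proof.* For (1), use the trivial group. For (2), let $\{\Sigma_s\}$ be the foliation generated by $\Sigma$. Use the leaves $r\Sigma_s\times\{z\}$ with $z\in\mathbb R^{n-n_0}$ and $r^2+|z|^2=1$, for which $k=n-n_0+1$. For (3), use the circle action $(e^{iat}z_1,e^{ibt}z_2)$ with $a,b$ coprime.

In (4), Theorem A gives one direction. A transitive group has no invariant regular cone. In cohomogeneity one, the orbits of the identity component form an isoparametric foliation, so there are at most three by [FTZ, Theorem 1.2]. ∎

Theorem A is the case $\lambda=n-1$ of the next result. Put $c_k=|\mathbb S^{k-1}|$, $\omega_k=c_k/k$, and
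$$
\Phi(r)=\frac{r^{2-k}}{k-2}\quad(k\ge3),\qquad\Phi(r)=\log\frac1r\quad(k=2).
$$

**Theorem C.** *Let $(M,\mathcal F)$ be of kind (I) or (II) with $k\ge2$, and let $\bar\lambda>0$. There is $C>0$ with the following property. For every $\lambda\in(0,\bar\lambda]$ and every integer $N\ge C\lambda$, problem (1.1) has a solution, constant on the leaves, for which $M\setminus\Omega$ is a disjoint union of $N$ tubes $P\times\overline{B^k}$ around principal leaves. If $\varepsilon$ is defined by $|M\setminus\Omega|=N\omega_k\varepsilon^k$, then*
$$
C^{-1}N/\lambda\le\Phi(\varepsilon)\le CN/\lambda .
$$
*Suppose in addition that the leaves are points, that $\lambda$ is fixed, and that $N\to\infty$. Then $\Phi(\varepsilon)\sim c_kN/(\lambda|M|)$, the holes are asymptotically round balls of radius $\varepsilon$, and their centres equidistribute in $M$.*

No stability of these solutions is claimed.

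### Method

We remove $N$ small holes from the leaf space. We *minimize* the first Dirichlet eigenvalue over their shapes, and then *maximize* over their centres and volumes, with the total volume fixed. Two arguments make this work uniformly in $N$. First, convexity of a Robin problem around each single hole gives a global inequality, (4.5), so no linearized operator coupling the holes has to be inverted. Second, moving one hole to the best available position shows that a maximizer cannot degenerate.

The reduction to finitely many parameters is in the spirit of [PS, Si, DS], and small holes were used to construct cones in [HKM]. Extremizing over configurations of many points has precedents for spikes [LNW] and for minimal doublings [KKMS, CS]. The scaling $N\asymp\Phi(\varepsilon)$ is the critical one for perforated domains [RT, CM].

## 2. The leaf space

Let $\pi:M\to X$ be the projection to the leaf space, with its quotient distance $d$. Let $\mu=\pi_*\mathrm{vol}$. We identify functions on $X$ with *basic* functions on $M$, meaning those constant on leaves. We use three facts.

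**(F1)** The leaves of maximal dimension fill an open set whose complement is a countable union of submanifolds of codimension at least two. The image $X_+$ of this open set is a $k$-dimensional Riemannian orbifold. Thus $X_+$ is locally the quotient of a ball in $\mathbb R^k$, carrying a smooth metric, by a finite linear group $\Gamma$ of isometries. The points with trivial local group form a connected open set $X_0$ of full measure. Over $X_0$, the map $\pi$ is a Riemannian submersion and a fibre bundle with fibre $P$.

**(F2)** The function $V(x)=\mathrm{vol}(\pi^{-1}x)$ on $X_0$ extends continuously to $X$. The extension is positive and smooth in the charts of $X_+$, and it vanishes outside $X_+$. Also $d\mu=V\,d\mathrm{vol}_X$.

**(F3)** Over $X_+$, the Laplacian of $M$ acts on basic functions as $L=V^{-1}\operatorname{div}(V\nabla\,\cdot\,)$.

Fact (F1) and the smoothness of $V$ on $X_+$ are standard; see [Br, Mo]. The mean curvature field of the principal leaves is projectable. This is clear in case (I), and for case (II) see [AR, LR]. By the first variation of volume its projection is $-\nabla\log V$, which gives (F3).

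It remains to see that $V\to0$ at leaves of dimension less than $e=\dim P$. In case (I), $V$ is a constant multiple of the norm of the $e$-th exterior power of the infinitesimal action, so this is clear. In case (II), the leaves are fibres of a single polynomial map [LR, Theorem 1.1]. They therefore have bounded degree, and Crofton's formula bounds the volume of a principal leaf inside any ball of radius $r$ by $Cr^e$. A principal leaf within distance $r$ of a fixed leaf of smaller dimension is covered by $Cr^{1-e}$ such balls. So its volume is $O(r)$.

Integrals over subsets of $X$, including hypersurfaces, always carry the weight $V$. We put
$$
s(p)=\min\{1,\ d(p,X\setminus X_0)\}.
$$
A compact set $K\subset X_+$ is covered by finitely many charts. In a chart, $X\setminus X_0$ lifts to the union of the proper subspaces $\operatorname{Fix}\gamma$ with $\gamma\ne1$, and $|\gamma x-x|\ge c\operatorname{dist}(x,\operatorname{Fix}\gamma)$. Hence there is $c=c(K)>0$ such that:

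* for $p\in K\cap X_0$, the ball $B(p,c\,s(p))$ is a normal coordinate ball in $X_0$ with uniformly bounded geometry;
* every ball of small radius $\rho$ centred in $K$ contains a point $q$ with $s(q)\ge c\rho$.

## 3. One hole

This section takes place in $\mathbb R^k$. Fix an integer $\ell>k/2+3$. For a function $\xi$ on $\mathbb S^{k-1}$, let $\xi^{(j)}$ be its component in the spherical harmonics of degree $j$. For small $\delta>0$, set
$$
\mathcal B=\{\xi:\ \xi^{(0)}=\xi^{(1)}=0,\ \|\xi\|\le\delta\},\qquad\|\xi\|^2=\sum_{j\ge2}j^{2\ell-1}\|\xi^{(j)}\|_{L^2}^2 .
$$
This norm is equivalent to that of $H^{\ell-1/2}$. The set $\mathcal B$ is convex, $O(k)$-invariant and compact in $C^3$. We take $\delta$ so small that $|\xi|\le1/2$ on $\mathcal B$. Define
$$
D_\xi=\{r\theta:\ \theta\in\mathbb S^{k-1},\ 0\le r\le(1+\xi(\theta))^{1/k}\}.
$$
Every $D_\xi$ has volume $\omega_k$.

**Proposition 3.1.** *There are $\delta>0$ and $T_0\ge5$, depending only on $k$ and $\ell$, with the following property. Let $T\ge T_0$. Let $a$ be a smooth symmetric matrix field and $\kappa$ a constant, with*
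$$\|a-I\|_{C^{\ell+2}(B_T)}+|\kappa|\le1/T.$$
*Let $\xi\in\mathcal B$, and let $u>0$ solve $\operatorname{div}(a\nabla u)+\kappa u=0$ in $B_T\setminus D_\xi$ with $u=0$ on $\partial D_\xi$. Let $g(\theta)$ be the value of $a\nabla u\cdot\nabla u$ at the point of $\partial D_\xi$ in the direction $\theta$. Assume that*
$$
\int_{\mathbb S^{k-1}}g\,(\xi'-\xi)\ge0\qquad\text{for all }\xi'\in\mathcal B. \tag{3.1}
$$

*(a) Then $g(\theta)=A+\mathbf b\cdot\theta$ for some $A>0$ and $\mathbf b\in\mathbb R^k$. Moreover $\|\xi\|+|\mathbf b|/A\to0$ as $T\to\infty$, uniformly in the data.*

*(b) Put $\beta=(a\nabla u\cdot\theta)/u$ on $\partial B_3$. If $\xi'\in\mathcal B$ and $v\in H^1(B_3)$ vanishes on $D_{\xi'}$, then*
$$
Q(v):=\int_{B_3}\bigl(a\nabla v\cdot\nabla v-\kappa v^2\bigr)-\int_{\partial B_3}\beta v^2\ge0 .
$$
*The inequality is strict if $\xi'\ne\xi$ and $v\not\equiv0$ on $\partial B_3$.*

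*Proof.* Let $\mathcal A=B_3\setminus\overline{B_1}$. Choose a bounded extension operator $\mathcal E:H^{\ell-1/2}(\mathbb S^{k-1})\to H^\ell(\mathcal A)$ whose values vanish for $|y|\ge2$. For small $\delta$, the map $\Psi_\xi(y)=(1+\mathcal E\xi(y))^{1/k}y$ is a diffeomorphism from $\mathcal A$ onto $B_3\setminus D_\xi$.

Pulled back by $\Psi_\xi$, our equations have coefficients in the algebra $H^{\ell-1}(\mathcal A)$. For $a=I$ and $\kappa=0$ these depend smoothly on $\xi$. Passing to general $(a,\kappa)$ changes them by $O(1/T)$. Near the Laplacian, the solution of the Dirichlet problem in $H^\ell(\mathcal A)\subset C^3(\overline{\mathcal A})$ depends smoothly on the coefficients and the boundary data.

*Step 1: the exterior solution.* Invert the exterior of $D_\xi$ in the unit sphere and add the origin. Take the Green function of this bounded domain with singularity $\Phi(|y|)$ at $0$, and let $h_\xi$ be its Kelvin transform. By Bôcher's theorem, every positive harmonic function outside $D_\xi$ that vanishes on $\partial D_\xi$ is a multiple of $h_\xi$. We have $h_0=\Phi(1)-\Phi(r)$.

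Let $\mathcal N(\xi)\in H^{\ell-3/2}(\mathbb S^{k-1})$ be the boundary value of $|\nabla h_\xi|^2$, as a function of $\theta$. It depends smoothly on $\xi$, by the same pull-back argument applied to the regular part of the Green function. The derivative of $h_\xi$ at $0$ in the direction $\xi$ is $-\frac1k\sum_jr^{2-k-j}\xi^{(j)}$. Since $\partial_r|\nabla h_0|^2=-2(k-1)$ at $r=1$, we obtain
$$
\mathcal N(\xi)=1+\frac2k\sum_{j\ge2}(j-1)\xi^{(j)}+O(\|\xi\|^2)\quad\text{in }H^{\ell-3/2}.
$$

*Step 2: proof of (a).* Normalize $u$ so that $u=h_\xi$ at the point $(2,0,\dots,0)$. We claim that $u-h_\xi\to0$ in $C^{\ell+1}(\{2\le|y|\le4\})$ as $T\to\infty$, uniformly in the data.

Indeed, along any sequence we may assume $\xi\to\xi_\infty$ in $C^3$. Harnack's inequality, the maximum principle and elliptic estimates give a subsequential limit of $u$. It is positive and harmonic outside $D_{\xi_\infty}$ and vanishes on the boundary. By Step 1 it equals $h_{\xi_\infty}$, which proves the claim.

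The Dirichlet problem on $\mathcal A$ now gives $(u-h_\xi)\circ\Psi_\xi\to0$ in $H^\ell(\mathcal A)$. Hence
$$
g=1+\frac2k\sum_{j\ge2}(j-1)\xi^{(j)}+\mathsf e,\qquad\|\mathsf e\|_{H^{\ell-3/2}}\le C\|\xi\|^2+o(1). \tag{3.2}
$$
By (3.1), $\xi$ minimizes a linear functional on the Hilbert ball $\mathcal B$. So there is $\alpha\ge0$ with $g^{(j)}=-\alpha j^{2\ell-1}\xi^{(j)}$ for all $j\ge2$, and $\alpha=0$ if $\|\xi\|<\delta$. Thus
$$
\Bigl(\tfrac2k(j-1)+\alpha j^{2\ell-1}\Bigr)\xi^{(j)}=-\mathsf e^{(j)}\qquad(j\ge2).
$$
It follows that $\|\xi\|\le C_1\|\xi\|^2+o(1)$, with $C_1$ independent of $\delta$. Choose $\delta\le1/(2C_1)$. Then $\|\xi\|=o(1)$, so $\alpha=0$ for large $T$. Together with (3.2), this proves (a). It also shows that $\beta\to\beta_0:=h_0'(3)/h_0(3)$ in $C^\ell(\partial B_3)$.

*Step 3: a model inequality.* Let
$$
q(\phi)=\int_{\mathcal A}|\nabla\phi|^2-\beta_0\int_{\partial B_3}\phi^2-(k-1)\int_{\partial B_1}\phi^2 .
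$$
Let $\mathcal H$ consist of those $\phi\in H^1(\mathcal A)$ that have mean zero on $\partial B_3$ and no components of degree $0$ or $1$ on $\partial B_1$. We claim that
$$
q(\phi)\ge c\|\phi\|_{H^1}^2\qquad\text{for }\phi\in\mathcal H. \tag{3.3}
$$
The form $q$ is a compact perturbation of $\|\cdot\|^2_{H^1}$. So it suffices to prove strict positivity on each mode $f(r)Y_j(\theta)$.

If $j\le1$, then $f(1)=0$, and Cauchy–Schwarz gives $\int_1^3f'^2r^{k-1}dr\ge3^{k-1}\beta_0f(3)^2$. Strict positivity follows from the angular term when $j=1$, and from $f(3)=0$ when $j=0$.

If $j\ge2$, the angular eigenvalue is at least $2k$. The positive function $\varphi=r^{-k}+r^2/(k+2)$ solves $(r^{k-1}\varphi')'=2kr^{k-3}\varphi$. Therefore
$$
\int_1^3\Bigl(f'^2+\frac{2k}{r^2}f^2\Bigr)r^{k-1}dr\ge\Bigl[r^{k-1}\frac{\varphi'}{\varphi}f^2\Bigr]_1^3 .
$$
Strict positivity now follows from
$$
-\frac{\varphi'(1)}{\varphi(1)}=k-1+\frac1{k+3},\qquad\frac{3\varphi'(3)}{\varphi(3)}>1>\frac1{\log3}\ge3\beta_0 .
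$$
Here $3\varphi'(3)>\varphi(3)$ is equivalent to $3^{k+2}>(k+1)(k+2)$. This proves (3.3).

*Step 4: proof of (b).* Put $\zeta=\xi'-\xi$, $D_t=D_{\xi+t\zeta}$ and $r_t=(1+\xi+t\zeta)^{1/k}$ for $0\le t\le1$. Consider the eigenvalue problem
$$
\operatorname{div}(a\nabla w)+\kappa w=0\ \text{ in }B_3\setminus D_t,\qquad w=0\ \text{ on }\partial D_t,\qquad a\nabla w\cdot\theta=(\beta+\sigma)w\ \text{ on }\partial B_3,
$$
with the normalization $\int_{\partial B_3}w^2=1$.

For the unit ball and $(a,\kappa,\beta)=(I,0,\beta_0)$, the first eigenvalue is $0$. It is simple, and its eigenfunction is a multiple of $h_0$. The implicit function theorem on $\mathcal A$ gives eigenpairs $(w_t,\sigma(t))$ that are smooth in $t$. After pull-back, they are as close as we wish to the model pair in $H^\ell\times\mathbb R$ when $\delta$ and $1/T$ are small.

In particular $w_t>0$. So $\sigma(t)$ is the first eigenvalue, and $Q(v)\ge\sigma(1)\int_{\partial B_3}v^2$. By the definition of $\beta$, the function $w_0$ is a multiple of $u$ and $\sigma(0)=0$.

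Hadamard's formula gives
$$
\dot\sigma=\frac1k\int_{\mathbb S^{k-1}}(a\nabla w\cdot\nabla w)(r_t\theta)\,\zeta\,d\theta. \tag{3.4}
$$
So $\dot\sigma(0)=0$ by (a). The derivative $\dot w$ solves the same interior equation as $w$, and
$$
\dot w=-\dot r_t\,\partial_rw\ \text{ on }\partial D_t,\qquad a\nabla\dot w\cdot\theta=(\beta+\sigma)\dot w+\dot\sigma w\ \text{ on }\partial B_3,\qquad\int_{\partial B_3}w\dot w=0 .
$$
Differentiate (3.4), use $\zeta=kr_t^{k-1}\dot r_t$, and integrate by parts. This gives
$$
\frac{\ddot\sigma}2=\int_{B_3\setminus D_t}\bigl(a\nabla\dot w\cdot\nabla\dot w-\kappa\dot w^2\bigr)-\int_{\partial B_3}(\beta+\sigma)\dot w^2+\int_{\mathbb S^{k-1}}\frac{\partial_r(a\nabla w\cdot\nabla w)}{2(\partial_rw)^2}\,\dot w^2\,r_t^{k-1}d\theta ,
$$
where the last integrand is evaluated at $r_t\theta$.

Let $\phi=\dot w\circ\Psi_{\xi+t\zeta}$, and let $\eta$ denote quantities that tend to zero with $\delta+1/T$. The quotient in the last integral is within $\eta$ of $-(k-1)$. Hence $\ddot\sigma/2\ge q(\phi)-\eta\|\phi\|_{H^1}^2$.

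On $\partial B_1$, the function $\phi$ equals $\zeta$ times a function uniformly within $\eta$ of a fixed nonzero constant. On $\partial B_3$, it is orthogonal to the nearly constant function $w$. So its distance from $\mathcal H$ is at most $\eta\|\phi\|_{H^1}$. By (3.3), $\ddot\sigma>0$ whenever $\zeta\ne0$, provided $\delta$ and $1/T_0$ are small. Thus $\sigma(1)>0$ if $\xi'\neq\xi$, and (b) follows. ∎

## 4. Many holes

### Constants

Fix a number $\bar t>0$ and a compact set $K_0\subset X_0$ of positive measure. They will be specified in Section 7. Put
$$
C_0=4c_k(\max V)^{2/k}/|M|,\qquad\Lambda_*=C_0\bar t .
$$
By Moser iteration there is $U_*$ such that $u\le U_*$ whenever $0\le u\in H^1(M)$, $\Delta u\ge-\Lambda_*u$ and $\|u\|_2=1$. Choose $V_1>0$ with $U_*^2\,\mu(\{V<V_1\})\le1/2$. Every continuous basic $u$ of this kind then satisfies
$$
\max_XV^{1/k}u\ge S_*:=V_1^{1/k}(2|M|)^{-1/2}.
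$$
Finally, set
$$
V_0=\min\Bigl\{\tfrac12(S_*/U_*)^k,\ \min_{K_0}V\Bigr\},\qquad K=\{V\ge V_0\}.
$$

From now on $\varepsilon>0$ is small, and $o(1)$ refers to $\varepsilon\to0$ with these constants fixed. All estimates are uniform in the number of holes and in their parameters. To prove them we consider arbitrary sequences with $\varepsilon\to0$, suppress the index, and pass to subsequences freely.

Call a sequence of lengths $\rho$ *remote* if $\Phi(\min\{\rho,1/2\})=o(\Phi(\varepsilon))$. For $k\ge3$ this means $\rho/\varepsilon\to\infty$. For $k=2$ it means $\rho\ge\varepsilon^{o(1)}$. Constant multiples of remote lengths are remote. If $\rho$ is remote, there is a remote $\rho'\to0$ with $\rho'=o(\rho)$.

### Configurations

Given a *centre* $p\in K\cap X_0$ and a *mass* $m\in[1/2,2]$, put $\tau=\varepsilon(m/V(p))^{1/k}$. Then $\tau\asymp\varepsilon$ and
$$
\frac{V(p)^{1-2/k}}{\Phi(\tau)}=(1+o(1))\frac{m^{1-2/k}}{\Phi(\varepsilon)}. \tag{4.1}
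$$
In normal coordinates $x$ at $p$, write $d\mu=V(p)J(x)\,dx$, so that $J(0)=1$. Introduce the smooth coordinates
$$
y=\frac x\tau\Bigl(k\int_0^1t^{k-1}J(tx)\,dt\Bigr)^{1/k}.
$$
In these coordinates,
$$
d\mu=m\varepsilon^k\,dy,\qquad|\nabla v|^2=\tau^{-2}a\nabla_yv\cdot\nabla_yv,\qquad L=\tau^{-2}\operatorname{div}(a\nabla_y\,\cdot\,),
$$
and $a\to I$ smoothly on bounded sets. Fix $R$ so large that, whenever $s(p)\ge R\varepsilon$, the set $\{|y|\le T_0\}$ is an embedded ball in $X_0\cap B(p,R\varepsilon/3)$.

A *configuration* is a family $\mathcal C=(p_i,m_i)_{i=1}^N$ with $0\le N\le\bar t\,\Phi(\varepsilon)$ and
$$
V(p_i)\ge V_0,\qquad s(p_i)\ge R\varepsilon,\qquad d(p_i,p_j)\ge R\varepsilon\ \ (i\ne j),\qquad\tfrac12\le m_i\le2. \tag{4.2}
$$
Note that $N\varepsilon^k=o(1)$.

Given *shapes* $\xi=(\xi_i)\in\mathcal B^N$, the $i$-th *hole* $D_i$ is the set $D_{\xi_i}$ in the $y$-coordinates of $(p_i,m_i)$. It has measure $\omega_km_i\varepsilon^k$, and it lies between $B(p_i,\tau_i/2)$ and $B(p_i,2\tau_i)$. Its preimage in $M$ is a tube $P\times\overline{B^k}$. Since $k\ge2$, the complement $\Omega(\mathcal C,\xi)$ of the tubes is connected.

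The first Dirichlet eigenfunction of $\Omega(\mathcal C,\xi)$ is basic. Indeed, a nonnegative minimizer of the Rayleigh quotient among basic functions solves the eigenvalue equation over $X_+$, by (F3). The remaining set has zero capacity by (F1), so it is removable.

Define
$$
\Lambda(\mathcal C)=\min_{\xi\in\mathcal B^N}\lambda_1\bigl(\Omega(\mathcal C,\xi)\bigr).
$$
Since $\mathcal B$ is compact, the minimum is attained, and for fixed $N$ it is continuous in $(\varepsilon,\mathcal C)$. It does not depend on the frames used for the normal coordinates. For $N=0$ we have $\Lambda=0$, with constant eigenfunction.

### Cutoff functions

The length $\rho_\varepsilon=\Phi(\varepsilon)^{-1/(k-1)}$ is remote, and $N\rho_\varepsilon^k=o(1)$. Given $(p,m)$, let $\tau'=(1+o(1))\tau$ be the radius of the smallest closed ball about $p$ that contains the hole of shape $0$. Put
$$
F(r)=\frac{\Phi(\tau')-\Phi(r)}{\Phi(\tau')-\Phi(\rho_\varepsilon)}\quad(\tau'\le r\le\rho_\varepsilon),\qquad f_{p,m}=F(d(p,\cdot)),
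$$
where $F$ is extended by $0$ on the left and by $1$ on the right.

The ball $B(p,\rho_\varepsilon)$ may meet $X\setminus X_0$. Define $\exp_p$ in an orbifold chart, and let
$$
Z_r=\{\theta\in\mathbb S^{k-1}:\ d(p,\exp_pr\theta)=r\}.
$$
Every point at distance $r\le\rho_\varepsilon$ from $p$ equals $\exp_pr\theta$ for some $\theta\in Z_r$. Polar coordinates and (4.1) therefore give, for every bounded $\psi$,
$$
\int\psi^2|\nabla f_{p,m}|^2\le(1+o(1))\frac{m^{1-2/k}}{\Phi(\varepsilon)}\int_{\tau'}^{\rho_\varepsilon}\!\!\int_{Z_r}(V^{1/k}\psi)^2(\exp_pr\theta)\,d\theta\,dF(r). \tag{4.3}
$$
Use $\min_if_{p_i,m_i}$ as a test function. It equals $1$ outside a set of measure $o(1)$, so
$$
\Lambda(\mathcal C)\le\frac{(1+o(1))\,c_k}{|M|\,\Phi(\varepsilon)}\sum_iV(p_i)^{2/k}m_i^{1-2/k}\le\frac{C_0N}{\Phi(\varepsilon)}\le\Lambda_*. \tag{4.4}
$$

### Optimal shapes

**Proposition 4.1.** *For small $\varepsilon$, every configuration $\mathcal C$ has a unique minimizing family of shapes $\xi$. Let $u$ be the corresponding positive eigenfunction, with $\|u\|_2=1$, extended by zero. We call it the ground state of $\mathcal C$.*

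*(a) On $\partial D_i$ we have $|\nabla u|^2=A_i+\mathbf b_i\cdot\theta$. If $s(p_i)$ and $\min_{j\ne i}d(p_i,p_j)$ are remote, then $\|\xi_i\|+|\mathbf b_i|/A_i=o(1)$.*

*(b) Let $O$ be the complement in $X$ of the $N$ sets $\{|y|\le3\}$. If a basic function $v\in H^1(M)$ vanishes on the holes of $\mathcal C$ for some choice of shapes $\xi'\in\mathcal B^N$, then*
$$
\int\bigl(|\nabla v|^2-\Lambda(\mathcal C)v^2\bigr)\ge\int_Ou^2\,|\nabla(v/u)|^2. \tag{4.5}
$$

*(c) Let $\mathcal C_t$, $t\ge0$, be a smooth path of configurations starting at $\mathcal C$. Then*
$$
\frac d{dt}\Big|_{0^+}\Lambda(\mathcal C_t)=\sum_i\int_{\partial D_i}|\nabla u|^2\,W,
$$
*where $W$ is the outward normal velocity of the holes when their shapes are held fixed in smoothly varying frames. In particular, $\partial\Lambda/\partial m_i=\omega_k\varepsilon^kA_i$.*

*Proof.* Take any minimizer $\xi$. By Hadamard's formula, (3.1) holds at each hole. By (4.4), $\kappa=\Lambda(\mathcal C)\tau_i^2=o(1)$. So Proposition 3.1 applies with $T=T_0$. In the remote case it eventually applies with any fixed $T$. This gives (a).

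For (b), integrate the identity
$$
|\nabla v|^2-\Lambda v^2=u^2|\nabla(v/u)|^2+\operatorname{div}(v^2\nabla u/u)
$$
over $\pi^{-1}(O)$. The difference of the two sides of (4.5) is then $\sum_im_i\varepsilon^k\tau_i^{-2}Q_i(v)$, where $Q_i$ is the form of Proposition 3.1(b) at the $i$-th hole. Each term is nonnegative.

Suppose $\xi'$ is another minimizer and $v$ is its positive eigenfunction. Then the left side of (4.5) vanishes, so every $Q_i(v)$ vanishes. Hence $\xi'=\xi$.

For (c), write $\lambda(t,\xi')=\lambda_1(\Omega(\mathcal C_t,\xi'))$. Hadamard's formula and elliptic estimates show that $\partial_t\lambda$ is jointly continuous, with the $C^3$ topology on $\mathcal B^N$. By compactness and uniqueness, the minimizers $\xi_t$ tend to $\xi$ as $t\to0$. Also
$$
\lambda(t,\xi_t)-\lambda(0,\xi_t)\le\Lambda(\mathcal C_t)-\Lambda(\mathcal C)\le\lambda(t,\xi)-\lambda(0,\xi).
$$
So the derivative is $\partial_t\lambda(0,\xi)$, which is the stated formula. When $m_i$ varies, the boundary sweeps out measure at the rate $\varepsilon^k(1+\xi_i)\,d\theta/k$. Since $\xi_i$ is orthogonal to affine functions of $\theta$, the last assertion follows. ∎

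For a configuration $\mathcal C$ with ground state $u$, put $S(\mathcal C)=\max_XV^{1/k}u$. By (4.4) and the choice of constants,
$$
u\le U_*,\qquad S(\mathcal C)\ge S_*,\qquad V\ge2V_0\ \text{ at every maximum point of }V^{1/k}u. \tag{4.6}
$$

## 5. Adding one hole

In this section $\mathcal C'$ and $\mathcal C^+=\mathcal C'\cup\{(p,m)\}$ are configurations, with ground states $u$ and $v$ respectively. We write $S=S(\mathcal C')$. The holes common to the two configurations may have different optimal shapes in each.

Let $f=f_{p,m}$. Since $\int(|\nabla(uf)|^2-\Lambda(\mathcal C')u^2f^2)=\int u^2|\nabla f|^2$, the test function $uf$ gives
$$
\Lambda(\mathcal C^+)-\Lambda(\mathcal C')\le(1+o(1))\int u^2|\nabla f_{p,m}|^2=O\bigl(1/\Phi(\varepsilon)\bigr). \tag{5.1}
$$

**Lemma 5.1.** $\|u-v\|_2=o(1)$.

*Proof.* Pass to limits $u_\infty,v_\infty$, weakly in $H^1(M)$, strongly in $L^2$ and almost everywhere. By (4.5), (5.1) and Cauchy–Schwarz, $\int_O|u\nabla v-v\nabla u|\to0$. The complement of $O$ has measure $o(1)$, and $u,v$ are bounded in $L^\infty\cap H^1$. So the same limit holds on all of $M$, and
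$$
u_\infty\nabla v_\infty=v_\infty\nabla u_\infty. \tag{5.2}
$$

We next use a logarithmic estimate, as in [BP]. Define cutoffs for the holes of $\mathcal C'$ as in Section 4, but with $2\tau_i$ in place of $\tau_i'$. Let $\chi$ be their minimum, or $\chi=1$ if there are no holes. Then $\chi$ is supported in $\{u>0\}$, it tends to $1$ in measure, and $\int|\nabla\chi|^2\le C$. Testing the equation for $u$ with $\chi^2/u$ gives
$$
\int\chi^2|\nabla\log u|^2\le4\int|\nabla\chi|^2\le C.
$$
For fixed $\eta>0$, the fields $\chi\nabla u/(u+\eta)$ converge weakly in $L^2$ to $\nabla\log(u_\infty+\eta)$. Hence $\|\nabla\log(u_\infty+\eta)\|_2\le C$, uniformly in $\eta$.

Since $u_\infty$ is bounded and not identically zero, the functions $\log(u_\infty+\eta)$, $0<\eta<1$, are uniformly bounded on a fixed set of positive measure. Poincaré's inequality now gives $u_\infty>0$ almost everywhere and $\log u_\infty\in H^1(M)$. The same holds for $v_\infty$.

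By (5.2), $\log u_\infty-\log v_\infty$ is constant. Both functions have $L^2$ norm one, so they are equal. ∎

Call a sequence of points $x$ a *peak* if $V(x)^{1/k}u(x)=S-o(1)$. By (4.6) and the definition of $V_0$, a peak satisfies $V(x)\ge2V_0-o(1)$.

**Lemma 5.2.**

*(a) $S(\mathcal C^+)\le S+o(1)$.*

*(b) The distance from a peak $x$ to the centres of $\mathcal C'$ is remote. If $\rho\to0$ is negligible compared with this distance, then $V^{1/k}u=S+o(1)$ uniformly on $\overline B(x,\rho)$.*

*(c) If $x$ is a peak, and $d(x,p)$ is remote and tends to zero, then $v(x)=u(x)+o(1)$.*

*Proof.* First let $x$ be any sequence in $K$. We may assume that $x\to x_\infty$ and $SV(x)^{-1/k}\to b>0$. Lift everything to an orbifold chart centred at $x_\infty$, with group $\Gamma$. Let $B_r$ be the geodesic ball of small fixed radius $r$ about the centre of the chart. We let $\varepsilon\to0$ first and $r\to0$ afterwards. The constants $c$ and $C$ do not depend on $r$.

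Since $u\le SV^{-1/k}$, for small $\varepsilon$ we have
$$
u\le b+Cr\quad\text{on }B_{2r}. \tag{5.3}
$$
Let $H_u$ and $H_v$ be the $L$-harmonic functions on $B_r$ with boundary values $u$ and $v$. By Lemma 5.1 and compactness of the trace map, $H_u(x)-H_v(x)=o(1)$. Both $Lu$ and $Lv$ are at least $-\Lambda_*U_*$ in the sense of distributions. Hence
$$
u\le H_u+Cr^2,\qquad v\le H_v+Cr^2\qquad\text{on }B_r. \tag{5.4}
$$
It follows that $\limsup v(x)\le b+Cr$ for every small $r$. Therefore
$$
\limsup v(x)\le b. \tag{5.5}
$$
Taking $x$ to be a maximum point of $V^{1/k}v$ proves (a).

Now let $x$ be a peak, so that $u(x)\to b$. Let $\psi$ solve $-L\psi=\Lambda_*U_*$ in $B_{2r}$ with zero boundary values. With the constant of (5.3), put
$$
z=b+Cr-u+\psi .
$$
Then $z\ge0$ and $Lz\le0$ in $B_{2r}$. Also $z\ge b$ on the holes of $u$, while $z(x)\le Cr$ for small $\varepsilon$. The weak Harnack inequality gives
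$$
z\ge c\quad\text{on }B(p_j,2\tau_j),\quad\text{for every lifted centre }p_j\in B_{3r/2}\text{ of }\mathcal C'. \tag{5.6}
$$

Let $G$ be the Green function of $-L$ on $B_{2r}$. For pairs of points tending to the centre of the chart, $c\,\Phi(d)\le G\le C\,\Phi(d)$, where $d$ is their distance.

Suppose the first claim of (b) fails. Then, along a subsequence, some lifted centre $p_j$ satisfies $\Phi(d(x,p_j))\ge c'\Phi(\varepsilon)$, with $c'>0$ independent of $r$. By (5.6) and the maximum principle,
$$
z\ge c\min\{1,\ G(\cdot,p_j)/\Phi(\varepsilon)\}\quad\text{on }B_{2r}.
$$
At $x$ this contradicts $z(x)\le Cr$ when $r$ is small.

So the distance $d_0$ from $x$ to the centres is remote. The interior gradient estimate gives $|\nabla u|\le C/\min\{d_0,1\}$ on a ball about $x$ of radius $c\min\{d_0,1\}$. This proves the rest of (b).

For (c), lift $p$ to the chart, and consider on $B_r$ the function
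$$
Y=v-H_v+C'z+\frac{C'}{\Phi(\varepsilon)}\sum_{\gamma\in\Gamma}G(\cdot,\gamma p).
$$
We have $H_v\le U_*$. So for $C'$ large, independent of $r$, the function $Y$ is nonnegative on all the holes of $v$. On the old holes, whatever their shapes, this follows from (5.6). On the new hole it follows from the lower bound for $G$.

Also $Y\ge0$ on $\partial B_r$, and $LY\le0$ where $v>0$. Hence $Y\ge0$ on $B_r$. At $x$ the last term of $Y$ is $o(1)$, because $d(x,p)$ is remote. Using (5.4), we obtain
$$
v(x)\ge H_v(x)-Cr-o(1)\ge u(x)-Cr-o(1).
$$
Together with (5.5), this proves (c). ∎

**Lemma 5.3.** *Suppose that the new centre $p$ is a peak and that $s(p)$ is remote. Let $D$ be the optimal hole at $p$ in $\mathcal C^+$. Then $S(\mathcal C^+)=S+o(1)$, and*
$$
\Lambda(\mathcal C^+)-\Lambda(\mathcal C')\ge(1-o(1))\frac{c_kS^2m^{1-2/k}}{\Phi(\varepsilon)}, \tag{5.7}
$$
$$
\int_{\partial D}|\nabla v|=(1+o(1))\frac{c_kS\,V(p)^{1/k}m^{1-2/k}}{\Phi(\varepsilon)}. \tag{5.8}
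$$

*Proof.* By Lemma 5.2(b), we can choose a remote $\rho\to0$ that is negligible compared with $s(p)$ and with the distance from $p$ to the other centres. Then $B=B(p,\rho)$ is a normal coordinate ball contained in the set $O$ of $\mathcal C'$.

By Lemma 5.2(b) and (c), $u=u(p)+o(1)$ uniformly on $\overline B$, and $v=u(p)+o(1)$ uniformly on $\partial B$. With Lemma 5.2(a), this gives $S(\mathcal C^+)=S+o(1)$. By Proposition 4.1(a), $D$ lies between two balls about $p$ of radii $(1+o(1))\tau$.

Along each radial geodesic, $v/u$ passes from $0$ at radius $(1-o(1))\tau$ to $1+o(1)$ at radius $\rho$. By (4.5) and Cauchy–Schwarz along these geodesics,
$$
\Lambda(\mathcal C^+)-\Lambda(\mathcal C')\ge\int_Bu^2|\nabla(v/u)|^2\ge(1-o(1))\,u(p)^2\,\frac{c_kV(p)}{\Phi(\tau)}.
$$
By (4.1), this is (5.7).

Let $E$ equal $1$ on $D$, vanish on $\partial B$, and be $L$-harmonic in between. By the Dirichlet principle, the capacity $\mathrm{cap}=\int|\nabla E|^2=\int_{\partial B}|\nabla E|$ equals $(1+o(1))c_kV(p)/\Phi(\tau)$. In $B$, the distribution $-LE$ is a positive measure of mass $\mathrm{cap}$. Pairing it with the solution of $-L\psi=1$, $\psi|_{\partial B}=0$, gives $\int_BE\le C\rho^2\,\mathrm{cap}$. Green's identity now yields
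$$
\int_{\partial D}|\nabla v|=\int_{\partial B}v\,|\nabla E|+\Lambda(\mathcal C^+)\int_BvE=\bigl(u(p)+o(1)\bigr)\,\mathrm{cap}.
$$
By (4.1), this is (5.8). ∎

## 6. Maximizing configurations

For $1\le N\le\bar t\,\Phi(\varepsilon)$, define
$$
\Lambda_N(\varepsilon)=\max\Bigl\{\Lambda(\mathcal C):\ \mathcal C\text{ has }N\text{ holes and }\sum_im_i=N\Bigr\}.
$$
The set of competitors is compact. It is nonempty for small $\varepsilon$, because $N\varepsilon^k=o(1)$ allows us to place all the centres in $K_0$.

**Proposition 6.1.** *Let $\mathcal C$ be a maximizer, with ground state $v$. Uniformly in $i$, the lengths $s(p_i)$ and $\min_{j\ne i}d(p_i,p_j)$ are remote, $V(p_i)\ge2V_0-o(1)$, and $m_i=1+o(1)$. Moreover,*
$$
\int_{\partial D_i}|\nabla v|=(1+o(1))\frac{c_kS(\mathcal C)\,V(p_i)^{1/k}}{\Phi(\varepsilon)}. \tag{6.1}
$$
*In particular, all the inequalities (4.2) are strict for small $\varepsilon$.*

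*Proof.* Remove an arbitrary hole $(p,m)$ from $\mathcal C$. Call the resulting configuration $\mathcal C'$. Let $u$ be its ground state and let $S=S(\mathcal C')$.

*Step 1: move the hole.* Apply Lemma 5.2(b) at a maximum point of $V^{1/k}u$. With the last observation of Section 2, this gives a peak $q$ for which $s(q)$ is remote. The distance from $q$ to the centres of $\mathcal C'$ is also remote, and $V(q)\ge2V_0-o(1)$. So $\mathcal C'\cup\{(q,m)\}$ is a competitor. Maximality and (5.7) give
$$
\Lambda(\mathcal C)-\Lambda(\mathcal C')\ge(1-o(1))\,c_kS^2m^{1-2/k}/\Phi(\varepsilon).
$$
Compare this with (5.1) and (4.3) at the original centre $p$. We find
$$
\int_{\tau'}^{\rho_\varepsilon}\vartheta(r)\,dF(r)\ge1-o(1),\qquad\text{where}\quad\vartheta(r)=\frac1{c_kS^2}\int_{Z_r}(V^{1/k}u)^2(\exp_pr\theta)\,d\theta\le1 .
$$
Here $dF$ is a probability measure. Choose $\eta\to0$ with $\int(1-\vartheta)\,dF<\eta^2$. Then there are radii $r_1,r_2\in[\tau',\rho_\varepsilon]$ with
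$$
F(r_1)\le\eta,\qquad F(r_2)\ge1-\eta,\qquad\vartheta(r_1)\ge1-\eta,\qquad\vartheta(r_2)\ge1-\eta .
$$
The radius $r_1$ is eventually smaller than any given remote length. The radius $r_2$ is remote.

*Step 2: $p$ is a peak.* Since $\vartheta(r_1)\to1$, there is a peak at distance $r_1$ from $p$. By Lemma 5.2(b), $p$ is then itself a peak. So its distance from the other centres is remote, and $V(p)\ge2V_0-o(1)$.

*Step 3: $s(p)$ is remote.* Suppose that $s(p)<r_2/4$ along a subsequence. In a chart there is then $\gamma\in\Gamma$ with $0<l:=d(p,\gamma p)\le r_2/2$. Let $\theta$ make an angle at most $1/2$ with the direction from $p$ to $\gamma p$. In the chart,
$$
d(\exp_pr_2\theta,\gamma p)\le(r_2-l)+d(\exp_pl\theta,\gamma p)\le r_2-l+(1+o(1))\,l/2<r_2 .
$$
So $Z_{r_2}$ omits a spherical cap of fixed size. This contradicts $\vartheta(r_2)\to1$.

*Step 4: the masses.* By Steps 2 and 3, Lemma 5.3 applies to every hole of $\mathcal C$. By Proposition 4.1(a), the weighted area of $\partial D_i$ is $(1+o(1))c_kV(p_i)\tau_i^{k-1}$, and $|\nabla v|^2=(1+o(1))A_i$ on $\partial D_i$. Dividing (5.8) by the area gives
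$$
A_i=(1+o(1))\Bigl(\frac{S(\mathcal C)}{\varepsilon^{k-1}\Phi(\varepsilon)}\Bigr)^2m_i^{-2/k}. \tag{6.2}
$$
Let $m_i$ be the largest mass and $m_j$ the smallest. If $m_i>m_j$, then transferring mass from $i$ to $j$ is an admissible variation. So $A_j\le A_i$ by Proposition 4.1(c). By (6.2), $m_i\le(1+o(1))m_j$. The average mass is $1$, so all masses are $1+o(1)$. Now (6.1) follows from (5.8). ∎

**Proposition 6.2.** *For small $\varepsilon$, the domain given by a maximizer with its optimal shapes is smooth, and it is extremal with eigenvalue $\Lambda_N(\varepsilon)$.*

*Proof.* By Proposition 6.1, all small variations that preserve $\sum m_i$ are admissible. Varying the masses shows that all the $A_i$ are equal.

Suppose that $\mathbf b_i\ne0$, and put $\mathbf e=\mathbf b_i/|\mathbf b_i|$. Move $p_i$ with velocity $\mathbf e$, transport the frame in parallel, and keep $m_i$ and $\xi_i$ fixed. The measure of the hole does not change, so $\int_{\partial D_i}W=0$.

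A point with fixed coordinate $y$ is a smooth function of $(p_i,\tau_iy)$ that equals $p_i$ when $y=0$. So the points of $\partial D_i$ move with velocity $\mathbf e+O(\varepsilon)$. Since $\|\xi_i\|=o(1)$, we get $W=\mathbf e\cdot\theta+o(1)$. Also, the area element of $\partial D_i$ is a constant multiple of $(1+o(1))\,d\theta$. Proposition 4.1(c) now gives
$$
0=\int_{\partial D_i}(A_i+\mathbf b_i\cdot\theta)\,W=|\mathbf b_i|\int_{\partial D_i}(\mathbf e\cdot\theta)\bigl(\mathbf e\cdot\theta+o(1)\bigr)>0,
$$
a contradiction.

So the gradient of the ground state has the same positive length at every boundary point. A multiple of the ground state therefore solves (1.1). The boundary is $C^3$ and the solution is $C^2$ up to the boundary. By the regularity theorem of Kinderlehrer and Nirenberg [KN], the boundary is smooth, and it is analytic if $M$ is analytic. ∎

## 7. Proof of Theorems C and A

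It remains to prescribe the eigenvalue.

**Lemma 7.1.** *Given $\bar\lambda$, one can choose $K_0$ and $\bar t$ so that $\Lambda_N(\varepsilon)>\bar\lambda$ whenever $\varepsilon$ is small and $N=\bar t\,\Phi(\varepsilon)$.*

*Proof.* By the Sobolev and Hölder inequalities on $M$, we can choose a compact set $K_0\subset X_0$, with complement of small measure, such that
$$
\int_{X\setminus K_0}u^2\le\frac{\|u\|_{H^1}^2}{4(1+\bar\lambda)}\qquad\text{for all basic }u\in H^1(M).
$$
The constants $C_2$ and $C_3$ below depend only on $K_0$ and $(M,\mathcal F)$.

For small $\varrho$, a $\varrho$-separated subset of $K_0$ has at most $C_2\varrho^{-k}$ points. Take $\varrho=(C_2/N)^{1/k}$, so that $\varrho\to0$ and $\varrho/\varepsilon\to\infty$. Choose a maximal $\varrho$-separated set in $K_0$. The balls of radius $\varrho$ about its points cover $K_0$ with bounded overlap. Since $N\varepsilon^k=o(1)$, we can add further points of $K_0$ to obtain a configuration $\mathcal C$ with exactly $N$ holes, all of mass $1$.

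The ground state $u$ of $\mathcal C$ vanishes on each $B(p_i,\tau_i/2)$. So for $r\le\varrho$, Cauchy–Schwarz gives
$$
u(\exp_{p_i}r\theta)^2\le\Phi(\tau_i/2)\int_0^\varrho|\nabla u|^2(\exp_{p_i}t\theta)\,t^{k-1}dt .
$$
Integrate over the covering balls and sum:
$$
\int_{K_0}u^2\le C_3\varrho^k\Phi(\varepsilon)\int|\nabla u|^2=\frac{C_2C_3}{\bar t}\,\Lambda(\mathcal C).
$$
Choose $\bar t=4(1+\bar\lambda)C_2C_3$. Adding the two estimates gives $1\le(1+\Lambda(\mathcal C))/(2(1+\bar\lambda))$. Hence $\Lambda(\mathcal C)>\bar\lambda$. ∎

Fix these choices. Fix $\varepsilon_0$ so small that all the preceding conclusions hold for $\varepsilon\le\varepsilon_0$. For each $N\ge1$, the function $\Lambda_N$ is defined on the interval
$$
(0,\varepsilon_N]=\{0<\varepsilon\le\varepsilon_0:\ N\le\bar t\,\Phi(\varepsilon)\}.
$$
It is upper semicontinuous by compactness. It is also lower semicontinuous, because a maximizer satisfies (4.2) strictly and so remains a competitor for nearby $\varepsilon$.

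For the ground state $v$ of a maximizer, the divergence theorem gives
$$
\Lambda_N(\varepsilon)\int v=\sum_i\int_{\partial D_i}|\nabla v|. \tag{7.1}
$$
Combine this with (6.1), (4.6) and $\int v\le|M|^{1/2}$. Together with (4.4), we get
$$
\frac{c_0N}{\Phi(\varepsilon)}\le\Lambda_N(\varepsilon)\le\frac{C_0N}{\Phi(\varepsilon)} \tag{7.2}
$$
for some $c_0>0$. In particular, $\Lambda_N(\varepsilon)\to0$ as $\varepsilon\to0$ with $N$ fixed.

Now let $0<\lambda\le\bar\lambda$ and $N\ge\lambda\,\Phi(\varepsilon_0)/c_0$. If $\varepsilon_N=\varepsilon_0$, then $\Lambda_N(\varepsilon_N)\ge\lambda$ by (7.2). Otherwise $N=\bar t\,\Phi(\varepsilon_N)$, and $\Lambda_N(\varepsilon_N)>\lambda$ by Lemma 7.1. In both cases, the intermediate value theorem gives $\varepsilon$ with $\Lambda_N(\varepsilon)=\lambda$.

Proposition 6.2 provides the required solution. Its tubes have total volume $N\omega_k\varepsilon^k$, and (7.2) gives $\Phi(\varepsilon)\asymp N/\lambda$.

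Suppose finally that the leaves are points, so that $V\equiv1$. Fix $\lambda$ and let $N\to\infty$, so that $\varepsilon\to0$. By Propositions 6.1 and 4.1(a), the holes are asymptotically round with radius $\varepsilon$. Write $S=\max v$. By (7.1), (6.1) and the first inequality of (4.4),
$$
\lambda|M|\ge\lambda\int\frac vS=(1+o(1))\frac{c_kN}{\Phi(\varepsilon)}\ge(1-o(1))\,\lambda|M| .
$$
So $\Phi(\varepsilon)\sim c_kN/(\lambda|M|)$, and $v/S\to1$ in $L^1$. For $\varphi\in C^\infty(M)$, Green's identity and (6.1) give
$$
\int\frac vS\,(\Delta\varphi+\lambda\varphi)=\frac1S\sum_i\int_{\partial D_i}|\nabla v|\,\varphi=\frac{\lambda|M|}N\sum_i\varphi(p_i)+o(1).
$$
The left side tends to $\lambda\int\varphi$, so the centres equidistribute. This proves Theorem C.

For Theorem A, take $M=\mathbb S^{n-1}$ and $\lambda=\bar\lambda=n-1$. The density estimates follow from $1-\Theta(U_N)=N\omega_k\varepsilon^k/|\mathbb S^{n-1}|$ and $\Phi(\varepsilon)\asymp N$. ∎
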